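\documentclass{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exas}[equation]{Examples}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Hyp}[equation]{Hypothesis}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Rem}[equation]{Remark}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\U}{\mathscr{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\bV}{\mathbf{V}}
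\newcommand{\FF}{\mathbb{F}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\bP}{\overline{P}}
\newcommand{\te}{\widetilde{e}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Generic global representations]{Global representation theory:\\ Generic structure in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of finitely generated global representations modulo torsion, for every multiplicative global family of finite groups and over every field. We filter them by the exponential growth rate of their values on free profinite groups, prove that each layer has finite length, and classify its simple objects in terms of polynomial coefficient systems. From this we compute the Grothendieck group, obtain a dimension formula, and prove that local cohomology is finite. This includes the case of VI-modules in defining characteristic. The same argument identifies the layers of the Krull filtration of the category of functors between vector spaces over a finite field, and so proves Djament's extremely strong form of the artinian conjecture.
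\end{abstract}

\subjclass[2020]{18A25, 20C20, 20C33; 18E10, 20E18}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a structure theory for global representations modulo torsion. We exhibit explicit objects from which all finitely generated ones are built, with no restriction on the characteristic of the coefficients.

More precisely, let $\U$ be a multiplicative global family, that is, a class of finite groups closed under subgroups, quotients and finite products. Regard it as a category whose morphisms are conjugacy classes of surjections. Over a field $k$, the category of global representations is
\[
 \sA(\U)=\Fun(\U^{\mathrm{op}},\Mod k).
\]
An element of a global representation is \emph{torsion} if some surjection pulls it back to zero. In characteristic zero, $\sA(\U)$ was studied by Pol and Strickland \cite{PS22}. Barrero, Barthel, Pol, Strickland and Williamson \cite{BBPa} then showed that the homology of a non-zero perfect complex is never torsion, and made this the basis of their work on the Balmer spectrum \cite{BBPb}. Our subject is the category that remains when torsion is discarded. We write $\sG(\U)$ for the full subcategory spanned by the finitely generated objects in the quotient of $\sA(\U)$ by its torsion objects, and call its objects \emph{generic global representations}.

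Three cases motivate the study of this category:
\begin{enumerate}
\item \emph{Non-abelian families.} The category $\sA(\U)$ need not be locally noetherian \cite{PS22}, so one has to ask which parts of representation stability survive, for instance for the family of all finite groups.
\item \emph{VI-modules.} Elementary abelian groups, or more generally vector spaces over $\FF_q$, give the category of VI-modules. It is locally noetherian over any field \cite{PS17,SS17}. Nagpal \cite{Nag19,Nag21} determined its structure when $q$ is invertible in $k$, which leaves the case of defining characteristic.
\item \emph{Generic representation theory.} Allowing all linear maps gives the category $\mathcal F$ of functors from finite dimensional $\FF_q$-vector spaces to $\FF_q$-vector spaces \cite{Kuh94}. The artinian conjecture of Lannes and Schwartz, proved in \cite{PS17,SS17}, says that $\mathcal F$ is locally noetherian. Its strongest form, due to Djament \cite{Dja07}, predicts the layers of the Krull filtration of $\mathcal F$, and does not follow from those proofs.
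\end{enumerate}
We treat all three by one argument.

\subsection*{The structure theorem}
Let $F_m$ be the free pro-$\U$ group of rank $m$. A finitely generated global representation $M$ has a finite dimensional value $M(F_m)=\colim_N M(F_m/N)$, and we define its \emph{level} to be
\[
 \lim_{m\to\infty}\bigl(\dim M(F_m)\bigr)^{1/m}.
\]
A \emph{coefficient system of index $s$} is a contravariant functor $X$ on pairs $(F_m,N)$, where $N$ is an open normal subgroup of index $s$. It gives rise to a functor
\[
 \omega X(F_m)=\bigoplus_N X(F_m,N).
\]
We call $X$ \emph{outer} if inner automorphisms act trivially on it. We call it \emph{polynomial} if it is built from tensor products of the spaces of crossed homomorphisms $Z^1(F_m;S)$, where $S$ is a simple $\FF_p[F_m/N]$-module and $p$ is the characteristic of $k$; see Section~\ref{sec-coeff} for details. Polynomial systems have finite length. Our main result is Theorem~\ref{thm-global}:

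\begin{thmx}\label{thmA}
Let $\U$ be a non-trivial multiplicative global family and let $k$ be any field. Let $X$ range over the simple outer polynomial coefficient systems.
\begin{enumerate}
\item Every object of $\sG(\U)$ has a finite filtration whose quotients are subobjects of objects $\omega X$.
\item If $X$ has index $s$, then every non-zero subobject of $\omega X$ has level $s$, and every proper quotient has level less than $s$.
\item The objects of level at most $s$ have finite length modulo those of level less than $s$. The simple objects of this quotient are the $\omega X$ with $X$ of index $s$, and they are pairwise non-isomorphic.
\item The classes $[\omega X]$ form a basis of the Grothendieck group of $\sG(\U)$.
\end{enumerate}
The same holds for VI-modules over any finite field.
\end{thmx}

\subsection*{Growth and local cohomology}
Theorem~\ref{thmA} reduces many questions to the objects $\omega X$. We give two examples, in Theorems~\ref{thm-hilbert} and~\ref{thm-local}.

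\begin{thmx}\label{thmB}
Let $M$ be a finitely generated global representation or VI-module over any field. There are polynomials $f_s$, almost all zero and indexed by the orders of the groups in $\U$, such that
\[
 \dim M(F_m)=\sum_s f_s(m)\,s^m\qquad\text{for } m\gg0.
\]
Moreover, the local cohomology of the functor $F_m\mapsto M(F_m)$ has finite total dimension.
\end{thmx}

In particular, the dimension of a finitely generated VI-module is eventually a polynomial in $m$ and $q^m$. An expression of this shape with unspecified integers $s$ follows from \cite[\S8.1]{SS17}; the new point is which integers occur.

\subsection*{The Krull filtration}
The way in which the layers fit together depends on the characteristic. Theorems~\ref{thm-nonmodular} and~\ref{thm-krull} describe the two extremes.

\begin{thmx}\label{thmC}\leavevmode
\begin{enumerate}
\item Suppose that the orders of the groups in $\U$ are invertible in $k$. Then every object of $\sG(\U)$ has finite length. The simple objects are indexed by pairs $(G,W)$, with $G\in\U$ and $W$ a simple $k[\Out(G)]$-module.
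\item Suppose that $\U$ consists of $p$-groups and $k$ has characteristic $p$. Then the $n$-th stage of the Krull filtration of $\sG(\U)$ consists of the objects of level at most $p^n$. The simple objects of the $n$-th layer are indexed by triples $(G,W,L)$, with $|G|=p^n$, with $W$ as above, and with $L$ a simple polynomial functor on $\FF_p$-vector spaces.
\end{enumerate}
\end{thmx}

Thus the simple generic VI-modules in defining characteristic are exactly the simple polynomial functors.

Now let $\mathcal K_n$ denote the Krull filtration of $\mathcal F$. Let $\mathcal F_{\mathrm{Gr},n}$ be the category of functors on pairs $(V,U)$, where $U\subseteq V$ has dimension $n$ and morphisms carry $U$ onto $U'$. Put $\omega_nX(V)=\bigoplus_UX(V,U)$. In Theorem~\ref{thm-djament} we prove the \emph{conjecture artinienne extr\^emement forte} of \cite[\S12]{Dja07}:

\begin{thmx}\label{thmD}
For every finite field $\FF_q$ and every $n\geq0$, the functor $\omega_n$ induces an equivalence between the category of locally finite objects of $\mathcal F_{\mathrm{Gr},n}$ and $\mathcal K_n/\mathcal K_{n-1}$.
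\end{thmx}

\subsection*{Method and related work}
The proof has two steps. We first show that every non-zero subobject of $\omega X$ contains, up to lower terms, the image of a product of relative augmentation ideals. We then show that the quotient by such a product is built from objects of smaller index. The second step is Theorem~\ref{thm-product}. It is proved in a category of modules over a group algebra, where group homology is available.

For $q=2$, Powell \cite{Pow98a} and Djament \cite{Dja09} analysed the second and third tensor powers of $V\mapsto\FF_2[V]$. They also proved simplicity theorems in all degrees, modulo a subcategory defined by a nilpotence condition \cite{Pow98b,Dja07}, and our first step is in the same spirit. Coefficient systems and the functor $\omega$ are the non-abelian versions of Djament's constructions, and Theorem~\ref{thmD} uses his computation of Ext groups. The idea that group cohomology controls products of difference operators appears in work of Austin \cite{Aus13}. Alternating sums like those of Construction~\ref{cons-cubes} are used for permutation modules in \cite{BKM21}. For VI-modules with $q$ invertible in $k$, Theorems~\ref{thmB} and~\ref{thmC}(a) are contained in \cite{Nag19,Nag21}. See also \cite{Gan26} for a recent axiomatic approach to generic categories in positive characteristic.

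We do not describe torsion global representations. Outside the setting of Theorem~\ref{thmD}, we determine the simple objects of the layers but not the extensions between them.

\subsection*{Conventions}
Throughout, $k$ is a field of characteristic $p\geq0$, and undecorated tensor products are over $k$. If $p=0$, then a $p$-group is a trivial group. Homomorphisms of profinite groups are continuous, and generation is topological. A class of objects in an abelian category has the \emph{two-out-of-three property} if it contains the third term of a short exact sequence whenever it contains the other two.

\section{Products of augmentation ideals}\label{sec-linear}

In this section we prove the result about polynomial functors on which the rest of the paper depends. We assume that $p>0$, fix a finite product $D$ of finite fields of characteristic $p$, and write $\fmod D$ for the category of finite $D$-modules.

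\begin{Rec}\label{rec-poly}
A functor $B\colon\fmod D\to\Mod k$ has \emph{degree at most $d$} if the maps $k[\Hom_D(V,V')]\to\Hom_k(BV,BV')$ vanish on the $(d+1)$-st power of the augmentation ideal $I$. Equivalently, its $(d+1)$-st cross effect is zero. We call $B$ \emph{finite} if it has finite degree and finite dimensional values. We use the following standard facts; compare \cite{Kuh94}.
\begin{enumerate}
\item Finite functors are closed under subquotients, extensions and tensor products. By the cross effect decomposition they have finite length, and $\dim B(V)$ is a polynomial in the multiplicities of the simple summands of $V$.
\item If $B$ has degree at most $d$, then each element of $B(V_0)$ determines a map $k[\Hom_D(V_0,-)]/I^{d+1}\to B$. Since $I^i/I^{i+1}$ is a quotient of $(I/I^2)^{\otimes i}$, the finite functors form the Serre subcategory generated by the tensor powers of $V\mapsto k\otimes_{\FF_p}V$.
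\item By the K\"unneth formula, the group homology $V\mapsto H_i(V;k)$ is a finite functor for each $i$.
\end{enumerate}
\end{Rec}

\begin{Def}
For $Y\in\fmod D$, let $R_Y$ be the functor to commutative rings given by $R_Y(V)=k[V\otimes_DY]$. An \emph{$R_Y$-module} is a functor $M\colon\fmod D\to\Mod k$ with a natural action of $R_Y(V)$ on $M(V)$. For $S\subseteq Y$, let $I_S$ be the kernel of $R_Y\to R_{Y/S}$. A \emph{product ideal} is an ideal $I_{S_1}\cdots I_{S_t}$, where $t\geq0$ and the $S_i$ are simple submodules of $Y$, not necessarily distinct.

We write $\sB_j(Y)$ for the Serre subcategory of $R_Y$-modules generated by the modules $R_{Y/Y'}\otimes B$, where $B$ is finite and $Y/Y'$ has length at most $j$. Thus $\sB_{-1}(Y)=0$.
\end{Def}

We will twice use the following observation about two-sided ideals in a ring:
\begin{equation}\label{eq-ideals}
 \text{if }\mathfrak a\subseteq\mathfrak b+\mathfrak n\text{ and }\mathfrak n^{d+1}=0,\text{ then }\mathfrak a^{2d+1}\subseteq\mathfrak b^{d+1}.
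\end{equation}

\begin{Lem}\label{lem-linear-isolation}
Let $L$ be a simple finite functor. Every non-zero $R_Y$-submodule $M$ of $R_Y\otimes L$ contains $J\otimes L$ for some product ideal $J$.
\end{Lem}
\begin{proof}
Choose $u=\sum_{j=0}^r[z_j]\otimes l_j\in M(V_0)$, with the $z_j\in V_0\otimes_DY$ distinct and $l_0\neq0$. After multiplying by $[-z_0]$ we can assume that $z_0=0$. For $j\geq1$, let $Y_j\neq0$ be the smallest submodule with $z_j\in V_0\otimes_DY_j$, and choose a simple submodule $S_j\subseteq Y_j$. Let $L$ have degree at most $d$, and put $J=\prod_{j\geq1}I_{S_j}^{2d+1}$.

Fix $V$. Put $Q=k[\Hom_D(V_0,V)]/I^{d+1}$, and let $\mathfrak n\subseteq R_Y(V)\otimes Q$ be generated by the augmentation ideal of $Q$. Consider the abelian group $\Pi=(V\otimes_DY)\times\Hom_D(V_0,V)$ and the maps
\begin{align*}
 \rho_j&\colon k[\Pi]\to R_Y(V)\otimes Q, & [z,f]&\mapsto[z+f(z_j)]\otimes[f],\\
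 \lambda_j&\colon Q\to L(V), & [f]&\mapsto f_*l_j.
\end{align*}
Each $\rho_j$ is a surjective ring homomorphism, and $\lambda_0$ is surjective because $L$ is simple. The map $\sum_j(1\otimes\lambda_j)\rho_j$ sends $[z,f]$ to $[z]\cdot f_*u$, so it takes values in $M(V)$.

For $j\geq1$, let $\mathfrak b_j\subseteq k[\Pi]$ be generated by the elements $1-[-f(z_j),f]$. Then $\rho_j(\mathfrak b_j)\subseteq\mathfrak n$, so $\mathfrak b=\prod_{j\geq1}\mathfrak b_j^{d+1}$ is killed by $\rho_1,\dots,\rho_r$. Hence $(1\otimes\lambda_0)\rho_0(\mathfrak b)\subseteq M(V)$. As $f$ varies, $f(z_j)$ runs through $V\otimes_DY_j$, and so $I_{S_j}(V)\otimes Q\subseteq\rho_0(\mathfrak b_j)+\mathfrak n$. By \eqref{eq-ideals} we have $J(V)\otimes Q\subseteq\rho_0(\mathfrak b)$, and the claim follows.
\end{proof}

\begin{Thm}\label{thm-product}
If $Y$ has length $n$, then $R_Y/J\in\sB_{n-1}(Y)$ for every product ideal $J$.
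\end{Thm}
\begin{proof}
We use induction on $n$. If $n=0$, then $J=R_Y$ and there is nothing to prove. Suppose that $n>0$, and abbreviate $\sB_j(Y)$ to $\sB_j$. Lemma~\ref{lem-linear-isolation} and the induction hypothesis give:
\begin{itemize}
\item[$(*)$] if $Y/Y'$ has length $j<n$ and $L$ is a simple finite functor, then every proper quotient of $R_{Y/Y'}\otimes L$ lies in $\sB_{j-1}$.
\end{itemize}
Fix a simple submodule $S\subseteq Y$. For an $R_Y$-module $M$, let $H_i(M)$ be the $R_Y$-module $V\mapsto H_i(V\otimes_DS;M(V))$. Call $M$ \emph{good} if $H_i(M)\in\sB_{n-1}$ for all $i$. By the long exact sequence, good modules have the two-out-of-three property.

Every generator $M=R_{Y/Y'}\otimes B$ of $\sB_{n-1}$ is good. Indeed, if $S\subseteq Y'$, then $V\otimes_DS$ acts trivially, and $H_i(M)$ is the tensor product of $M$ with the finite functor $H_i(-\otimes_DS;k)$. Otherwise the action is free, and the only non-zero homology is $H_0(M)=R_{Y/(Y'+S)}\otimes B$.

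We claim that every object of $\sB_j$ is good for $j<n$, and prove this by induction on $j$. Such an object has a finite filtration whose quotients have the form $M_1/M_2$, where $M_2\subsetneq M_1\subseteq R_{Y/Y'}\otimes L$ and $Y/Y'$ has length at most $j$. If $M_2\neq0$, then $M_1/M_2\in\sB_{j-1}$ by $(*)$. If $M_2=0$, then $(*)$ shows that $M_1$ is the kernel of a surjection from a good module to an object of $\sB_{j-1}$. In both cases $M_1/M_2$ is good, proving the claim.

Now suppose that $R_Y/J\in\sB_{n-1}$. There is an exact sequence
\[
 H_1(R_Y/J)\longrightarrow J/I_SJ\longrightarrow R_{Y/S},
\]
whose outer terms lie in $\sB_{n-1}$. Hence $J/I_SJ$ and $R_Y/I_SJ$ lie in $\sB_{n-1}$. As $S$ was arbitrary, the theorem follows by induction on the number of factors of $J$.
\end{proof}

\section{Functors on free groups}\label{sec-free}

In this section we introduce the two functor categories in which we will work, and compare them with $\sA(\U)$.

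\begin{Hyp}\label{hyp}
From now on, $\U$ is either a non-trivial multiplicative global family, or the class of finite dimensional $\FF_q$-vector spaces. We call the latter the \emph{linear case}. In it, all subgroups, homomorphisms, modules and crossed homomorphisms are understood to be $\FF_q$-linear, and all actions are trivial. With this reading the arguments below apply to both cases.
\end{Hyp}

\begin{Def}
Let $\sF$ be the category of contravariant functors from the groups $F_m$ and all homomorphisms to $\Mod k$. Define $\sE$ in the same way, using only surjective homomorphisms. We regard objects of $\sF$ as objects of $\sE$ by restriction. Torsion elements in $\sE$ are defined as for global representations. Objects coming from $\sF$ have no non-zero torsion elements, since surjections onto $F_m$ split.
\end{Def}

In the linear case, duality identifies $\sE=\sA(\U)$ with the category of VI-modules, and identifies $\sF$ with $\mathcal F$ when $k=\FF_q$.

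\begin{Cons}
For $G\in\U$ put $P_G=k[\Hom(-,G)]\in\sF$. In $\sE$ we have $P_G=\bigoplus_{H\leq G}\te_H$, where $\te_H$ is spanned by the surjections onto $H$.

We identify $P_G(F_m)$ with the group algebra $k[G^m]$, although the multiplication need not be natural. For $K\lhd G$, let $I(K)$ be the kernel of $P_G\to P_{G/K}$. Its value on $F_m$ is a two-sided ideal, and products of such ideals are formed rank by rank. Note that $I(KK')=I(K)+I(K')$. Concatenation of tuples identifies $k[G^m]\otimes k[G^b]$ with $k[G^{m+b}]$. If $a$ lies in a product of ideals $I(K)$, then so do $a\otimes a'$ and $a'\otimes a$ for any $a'$.

For $b\geq0$ put $\sh_bM(F)=M(F*F_b)$, where $*$ is the coproduct of pro-$\U$ groups. The projection that kills $F_b$ gives a natural map $\iota\colon M\to\sh_bM$. Its kernel is torsion, and it is split injective if $M\in\sF$. On $P_G$ it is given by $a\mapsto a\otimes[1]$.
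\end{Cons}

\begin{Lem}\label{lem-torsion}\leavevmode
\begin{enumerate}
\item Any two surjections $F_m\to G\leftarrow F_{m'}$ onto a finite group become equal after precomposing with suitable surjections from some $F_{m''}$. Hence $\te_G$ is generated modulo torsion by any one surjection.
\item The object $P_G$ is noetherian in $\sE$, and its torsion subquotients have finite total dimension.
\end{enumerate}
\end{Lem}
\begin{proof}
For (a), the fibre product is open in $F_m\times F_{m'}$, and so is a finitely generated pro-$\U$ group.

For (b), restrict $P_G$ to the maps induced by surjections between bases. The result is a finitely generated $\mathrm{FS}^{\mathrm{op}}$-module, and these are noetherian by \cite[\S8.1]{SS17}. So every subquotient of $P_G$ is finitely generated. Suppose that an element in rank $a$ is killed by a surjection $f\colon F_b\to F_a$. By Gasch\"utz's lemma \cite[Lemma 17.7.2]{FJ08}, every surjection $F_m\to F_a$ with $m\geq b$ is the composite of a surjection $F_m\to F_b$ with $f$. Thus the element generates a subobject that vanishes in ranks $m\geq b$.
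\end{proof}

\begin{Prop}\label{prop-compare}
For $M\in\sA(\U)$, define $\widehat M\in\sE$ by $\widehat M(F)=\colim_NM(F/N)$. This induces an exact and fully faithful functor between the quotients by torsion objects, and its essential image is closed under subquotients.
\end{Prop}
\begin{proof}
The functor is exact, and $M$ is torsion if and only if $\widehat M$ is. Given $M'\subseteq\widehat M$, let $M''(G)\subseteq M(G)$ consist of the elements whose pullback along some surjection $F_m\to G$ lies in $M'$. By Lemma~\ref{lem-torsion}(a), this defines a subobject of $M$, and $\widehat{M''}$ contains $M'$ with torsion quotient. So the induced functor is bijective on the subobjects of each object. Applying this to graphs of morphisms shows that it is fully faithful.
\end{proof}

\section{Polynomial coefficient systems}\label{sec-coeff}

In this section we construct the objects $\omega X$ and the filtration that they generate.

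\begin{Def}
For $G\in\U$, let $\Sigma(G)$ be a set of representatives for the simple $\FF_p[G]$-modules $S$ with $S\rtimes G\in\U$. It is empty if $p=0$. In the linear case it is $\{\FF_q\}$ if $p$ divides $q$, and is empty otherwise. Put $D_G=\prod_{S\in\Sigma(G)}\End_G(S)$. When this ring is zero, a finite functor on $\fmod D_G$ is just a finite dimensional vector space.

Let $\mathscr H_G$ be the category of homomorphisms $x\colon F\to G$, where $F$ is one of the $F_m$ and the morphisms are all homomorphisms over $G$. Let $\mathscr E_G$ be the full subcategory of surjections. For $S\in\Sigma(G)$, the group of crossed homomorphisms $Z^1(F;S)$ is a contravariant functor of $x$, and $Z^1(F_m;S)\cong S^m$. A contravariant functor from $\mathscr H_G$ or $\mathscr E_G$ to $\Mod k$ is \emph{polynomial} if it lies in the Serre subcategory generated by the finite tensor products of the functors $k\otimes_{\FF_p}Z^1(F;S)$. The empty tensor product is allowed.
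\end{Def}

\begin{Cons}\label{cons-V}
For $x\in\mathscr E_G$ put $V_S(x)=Z^1(F;S)/Z^1(G;S)$. These form a functor
\[
 \bV=(V_S)_{S\in\Sigma(G)}\colon\mathscr E_G^{\mathrm{op}}\to\fmod D_G.
\]
For each $S$, choose crossed homomorphisms representing a basis of $V_S(x)$ over $\End_G(S)$, say $r_S$ of them, and put $A_S=S^{r_S}$. For $\sigma\subseteq\Sigma(G)$ they define a homomorphism
\[
 \pi_\sigma\colon F\to A_\sigma\rtimes G,\qquad A_\sigma=\bigoplus_{S\in\sigma}A_S.
\]
The target lies in $\U$, as it is a fibre product of groups $S\rtimes G$.

We claim that $\pi_\sigma$ is surjective. A crossed homomorphism that vanishes on $\ker x$ comes from $G$, so no non-zero $G$-map $A_\sigma\to S$ kills the submodule $\pi_\sigma(\ker x)$. Since $A_\sigma$ is semisimple, this submodule is all of $A_\sigma$.
\end{Cons}

\begin{Lem}\label{lem-simple}
Polynomial functors on $\mathscr E_G$ have finite length. The simple ones are the functors $L\circ\bV$, where $L$ is a simple finite functor on $\fmod D_G$. Moreover, $B\mapsto B\circ\bV$ is fully faithful.
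\end{Lem}
\begin{proof}
The functor $\bV$ is full. Indeed, given a map $\bV(x)\to\bV(x')$, choose crossed homomorphisms representing the images of the basis elements. They define a homomorphism $F'\to A_{\Sigma(G)}\rtimes G$ over $G$, and any lift of it along $\pi_{\Sigma(G)}$ induces the given map. In addition, every $D_G$-module is a retract of some $\bV(x)$.

It follows that $B\mapsto B\circ\bV$ is fully faithful and preserves simple objects. Finally, $Z^1(F;S)$ is an extension of $V_S$ by a constant functor, so the remaining claims follow from Recollection~\ref{rec-poly}.
\end{proof}

\begin{Def}
Consider pairs $(F,N)$ with $N\lhd F$ open of index $s$. A morphism $(F',N')\to(F,N)$ is a homomorphism $f$ with $f^{-1}N=N'$. A \emph{coefficient system of index $s$} is a contravariant functor $X$ from this category to $\Mod k$. It is \emph{polynomial} if $x\mapsto X(F,\ker x)$ is a polynomial functor on $\mathscr E_G$ for each $G$ of order $s$. It is \emph{outer} if inner automorphisms of $F$ act trivially on each $X(F,N)$.

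We define $\omega X\in\sF$ by $\omega X(F)=\bigoplus_NX(F,N)$. Here $f\colon F'\to F$ maps $X(F,N)$ to $X(F',f^{-1}N)$ if $f^{-1}N$ has index $s$, and to zero otherwise. The functor $\omega$ is exact.
\end{Def}

\begin{Rem}\label{rem-clifford}
A coefficient system amounts to an $\Aut(G)$-equivariant functor on $\mathscr E_G$ for each isomorphism class of groups $G$ of order $s$. So polynomial systems have finite length, and a simple one is concentrated on a single $G$. Since socles are $\Aut(G)$-stable, a semisimple polynomial system restricts on $\mathscr E_G$ to $B\circ\bV$ for a semisimple finite functor $B$.
\end{Rem}

\begin{Exas}\label{ex-systems}\leavevmode
\begin{enumerate}
\item Suppose that the orders of the groups in $\U$ are invertible in $k$. Then $\Sigma(G)$ is empty, and a simple polynomial system is a simple $k[\Aut(G)]$-module $W$. It is outer if $W$ comes from $\Out(G)$, and then $\omega X$ is the object $e_{G,W}$ of \cite{PS22,BBPa}.
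\item Suppose that $p>0$ and $\U$ consists of $p$-groups, and put $q=p$. Alternatively, consider the linear case with $k\supseteq\FF_q$. We refer to both as \emph{defining characteristic}. Then $\Sigma(G)=\{\FF_q\}$ and
\[
 \bV(x)=\Hom(F,\FF_q)/\Hom(G,\FF_q).
\]
As this depends only on $\ker x$, an equivariant structure on $B\circ\bV$ is an action of $\Aut(G)$ on $B$. Simple finite functors $L$ have endomorphism ring $k$, since $\FF_q$ is a splitting field for the groups $\mathrm{GL}_r(\FF_q)$. So the simple systems are the $W\otimes(L\circ\bV)$, with $W$ a simple $k[\Aut(G)]$-module. They are all outer, because the inner automorphisms form a normal $p$-subgroup of $\Aut(G)$.
\end{enumerate}
\end{Exas}

\begin{Lem}\label{lem-dim}
If $X$ is a simple polynomial system concentrated on $G$, then there is a non-zero polynomial $f$ such that
\[
 \dim\omega X(F_m)=f(m)\sum_{H\leq G}\mu(H,G)\,|H|^m\qquad\text{for all }m\geq0.
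\]
Here $\mu$ is the M\"obius function of the subgroup lattice.
\end{Lem}
\begin{proof}
The sum counts the surjections $x\colon F_m\to G$, and each kernel arises from $|\Aut(G)|$ of them. The dimension of $V_S(x)$ is $m\dim S-\dim Z^1(G;S)$. Now use Remark~\ref{rem-clifford} and Recollection~\ref{rec-poly}(a).
\end{proof}

\begin{Def}
In $\sF$ put $\sL_0=0$. In $\sE$, let $\sL_0$ consist of the objects of finite total dimension. In either category, let $\sL_s$ be the Serre subcategory generated by $\sL_0$ and the objects $\omega X$ with $X$ polynomial of index at most $s$. Put $\sL_\infty=\bigcup_s\sL_s$.
\end{Def}

Restriction from $\sF$ to $\sE$ respects these filtrations. For a contravariant functor $Y$ on $\mathscr H_G$, define $\Omega_GY\in\sF$ by $\Omega_GY(F)=\bigoplus_{x\colon F\to G}Y(x)$.

\begin{Lem}\label{lem-Omega}
If $Y$ is polynomial, then $\Omega_GY\in\sL_{|G|}$. In particular, $P_G\in\sL_{|G|}$.
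\end{Lem}
\begin{proof}
Filter by the order of the image of $x$. The quotients are sums of objects $\omega X_H$ for $H\leq G$, where $X_H(F,N)$ is the sum of the $Y(x)$ over the surjections $x\colon F\to H$ with kernel $N$. The functor $Z^1(F;-)$ is exact, and the $H$-composition factors of any $S\in\Sigma(G)$ lie in $\Sigma(H)$. So $Y$ is polynomial on $\mathscr E_H$. The restriction of $X_H$ to $\mathscr E_H$ is the sum of the twists of $Y$ by the automorphisms of $H$, and is therefore polynomial too.
\end{proof}

\section{Cubes}\label{sec-cubes}

In this section we transport Theorem~\ref{thm-product} to the functors $P_G$, and prove a lemma that allows us to pass from $\sF$ to $\sE$. We fix a group $G\in\U$ of order $s$, a finite direct sum $A$ of modules in $\Sigma(G)$, and an integer $d\geq0$. We put $\hG=A\rtimes G$.

\begin{Cons}\label{cons-cubes}
Let $U_1,\dots,U_t$ be normal subgroups of $\hG$ with $[U_i,U_l]=1$ for $i\neq l$, and put $\Pi=U_1\times\dots\times U_t$. The group $\Pi\rtimes\hG$ embeds in $\hG^{t+1}$ and so lies in $\U$. For $\epsilon\in\{0,1\}^t$, the formula $(u,g)\mapsto u_1^{\epsilon_1}\cdots u_t^{\epsilon_t}g$ defines a homomorphism $\Pi\rtimes\hG\to\hG$. The alternating sum of these is a map
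\[
 \partial\colon P_{\Pi\rtimes\hG}\to P_{\hG},\qquad \partial[v,x]=(1-[v_1])\cdots(1-[v_t])\,[x].
\]
Its image is $I(U_1)\cdots I(U_t)$, which is therefore a subobject of $P_{\hG}$ in $\sF$.

For $H\leq\hG$ put $C_H=\partial(\te_{\Pi\rtimes H})\in\sE$. Let $\eta$ be a tuple generating $H$, and let $\upsilon_i$ be a tuple generating $U_i$. By Lemma~\ref{lem-torsion}(a), the object $C_H$ is generated modulo torsion by
\[
 c_H=[\eta]\otimes([1]-[\upsilon_1])\otimes\dots\otimes([1]-[\upsilon_t]).
\]
\end{Cons}

In particular, we can form $\bP=P_{\hG}/I(A)^{d+1}$. The lifts of $x\colon F\to G$ to $\hG$ correspond to elements of $Z^1(F;A)$. Thus $\bP=\Omega_GQ$ for the polynomial functor $Q(x)=k[Z^1(F;A)]/I^{d+1}$, and $\bP\in\sL_s$. As a vector space,
\begin{equation}\label{eq-Pbar}
 \bP(F_m)=Q_m\otimes k[G^m],\qquad Q_m=k[A^m]/I^{d+1}.
\end{equation}

Let $T_1,\dots,T_t$ be minimal normal subgroups of $G$, not necessarily distinct, that act trivially on $A$. They are then normal in $\hG$. Distinct ones commute. If $T_i$ is not a $p$-group, then $H_1(T_i^m;k)=0$ and so $I(T_i)^2=I(T_i)$. After deleting repetitions of such factors, the product $J=\prod_iI(T_i)$ has the form in Construction~\ref{cons-cubes}. We write $J\bP$ for its image in $\bP$.

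\begin{Prop}\label{prop-product}
The object $\bP/J\bP$ lies in $\sL_{s-1}$.
\end{Prop}
\begin{proof}
Under \eqref{eq-Pbar}, the subspace $J\bP$ is the tensor product of $Q_m$ with the corresponding ideal of $k[G^m]$. Let $Z$ be the subgroup generated by those $T_i$ that are $p$-groups, and let $J_p$ be the product of the corresponding factors of $J$. The subgroup generated by all the $T_i$ is the direct product of $Z$, an abelian group of order invertible in $k$, and the distinct non-abelian $T_i$.

Products of ideals agree with intersections in a semisimple commutative algebra, and also for ideals coming from different factors of a tensor product. A group algebra is free over the group algebra of a subgroup. It follows that $J$ is the intersection of $J_p$ with the ideals $I(T_i)$ for the remaining $i$. We have $\bP/I(T_i)\bP=\Omega_{G/T_i}Q\in\sL_{s-1}$ by Lemma~\ref{lem-Omega}, so it suffices to treat $J_p$.

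The group $Z$ is a direct sum of modules in $\Sigma(G/Z)$, since $T_i\rtimes G$ embeds in $G\times G$. Put $D=D_{G/Z}$ and $Y=(\Hom_{G/Z}(S,Z))_S\in\fmod D$. For $\bar x\colon F\to G/Z$ put $V(\bar x)=(Z^1(F;S))_S$, so that $V(\bar x)\otimes_DY=Z^1(F;Z)$. This group acts simply transitively on the set $\Lift(\bar x)$ of lifts of $\bar x$ to $G$. Hence the formula
\[
 \Psi M(F)=\bigoplus_{\bar x\colon F\to G/Z}Q(\bar x)\otimes k[\Lift(\bar x)]\otimes_{R_Y(V(\bar x))}M(V(\bar x))
\]
defines an exact functor from $R_Y$-modules to $\sF$.

The submodules $Y'\subseteq Y$ correspond to the subgroups $Z'\leq Z$ that are normal in $G$, and
\[
 \Psi(R_{Y/Y'}\otimes B)=\Omega_{G/Z'}\bigl(Q\otimes(B\circ V)\bigr).
\]
If $B$ is finite and $Y'\neq0$, then this lies in $\sL_{s-1}$ by Lemma~\ref{lem-Omega}. Finally, $\bP/J_p\bP=\Psi(R_Y/J')$ for a product ideal $J'$, so the claim follows from Theorem~\ref{thm-product}.
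\end{proof}

\begin{Lem}\label{lem-generic}
In the setting of Construction~\ref{cons-cubes}, put $\mathfrak J=I(U_1)\cdots I(U_t)$. Let $g\colon\mathfrak J\to M$ be an epimorphism in $\sE$ that kills $\mathfrak J\cap I(A)^{d+1}$. Suppose that $g(c_H)$ is torsion whenever $AH=\hG$. Then $M\in\sL_{s-1}$.
\end{Lem}
\begin{proof}
By Lemma~\ref{lem-torsion}(b), we may ignore torsion subquotients of $M$. Let $b$ be the total length of the tuples $\upsilon_i$, and write $\sh=\sh_b$. We extend $m$-tuples to $(m+b)$-tuples by identity elements. Let $w_i\in U_i^{m+b}$ be equal to $\upsilon_i$ on the $i$-th block of new coordinates, and to $1$ elsewhere.

We first show that $\mathfrak J/\sum_HC_H$ is torsion. Substitute
\[
 1-[v_i]=(1-[w_iv_i])-(1-[w_i])[v_i]
\]
into $\iota\partial[v,x]$ and expand. Up to sign, each term has the form $\partial[v',x']$, where on the new coordinates $x'$ is trivial and $v_i'$ agrees with $w_i$. The subgroup generated by $(v',x')$ then contains $\Pi$, and so equals $\Pi\rtimes H$ for some $H$. Thus each term lies in some $C_H$.

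Put $C_{>H}=\sum_{H'\supsetneq H}C_{H'}$ and $M_H=g(C_H+C_{>H})/g(C_{>H})$. It now suffices to show that $M_H\in\sL_{s-1}$ for each $H$. If $AH=\hG$, then $M_H$ is torsion by hypothesis. Suppose that $AH\neq\hG$, and put $\Lambda=\{i\mid U_i\not\leq H\}$. Define maps in $\sE$ by
\begin{align*}
 \partial'&\colon\te_{\Pi\rtimes H}\to P_H, & \partial'[v,x]&=\prod_{i\notin\Lambda}(1-[v_i])\cdot[x],\\
 \theta&\colon P_H\to\sh P_{\hG}, & \theta(a)&=\prod_{i\in\Lambda}(1-[w_i])\cdot\iota(a).
\end{align*}
Then $\theta\partial'$ takes values in $\sh C_H$. We claim that on $\te_{\Pi\rtimes H}$ we have
\begin{equation}\label{eq-swap}
 \iota\partial\equiv\theta\partial'\pmod{\sh C_{>H}}.
\end{equation}
To see this, replace $v_i$ by $w_i$ for one $i\in\Lambda$ at a time, using
\[
 (1-[v_i])-(1-[w_i])=(1-[v_iw_i^{-1}])[w_i].
\]
The error is $\partial[v',w_ix]$. Here $v_i'=v_iw_i^{-1}$, and for $l\neq i$ the tuple $v_l'$ is $w_l$ or $v_l$ according as $l$ has been treated or not. The old coordinates of $(v',w_ix)$ generate $H$ together with the factors of $\Pi$ that have not been treated, including $U_i$. The blocks that have been treated generate the other factors of $\Pi$. Adding the $i$-th block, we obtain $\Pi\rtimes U_iH$. So the error lies in $C_{U_iH}\subseteq C_{>H}$, proving \eqref{eq-swap}.

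Let $C'\subseteq P_H$ be the image of $\partial'$. Since $\theta$ preserves $I(A)^{d+1}$, the map $g\theta\colon C'\to\sh M_H$ factors through the image of $C'$ in $\bP$. This image is a subquotient of $P_{AH}/I(A)^{d+1}$, which lies in $\sL_{s-1}$ because $|AH/A|<s$. By \eqref{eq-swap}, the image of $\iota\colon M_H\to\sh M_H$ is contained in that of $g\theta$. As the kernel of $\iota$ is torsion, we conclude that $M_H\in\sL_{s-1}$.
\end{proof}

\section{The structure theorem}\label{sec-structure}

In this section we prove Theorem~\ref{thmA}. The main step is to show that non-zero subobjects of $\omega X$ are large.

\begin{Thm}\label{thm-isolation}
Let $X$ be a semisimple polynomial system of index $s$, and let $M$ be a non-zero subobject of $\omega X$, either in $\sF$ or in $\sE$. Then there is a non-zero subsystem $X'\subseteq X$ such that $\omega X'/(M\cap\omega X')\in\sL_{s-1}$.
\end{Thm}
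\begin{proof}
\emph{Step 1: decomposing an element.} For each $G$ of order $s$, the restriction of $X$ to $\mathscr E_G$ has the form $B\circ\bV$. Let $d$ bound the degrees of these functors $B$. The idempotents of $D_G$ give a decomposition $B=\bigoplus_{\sigma\subseteq\Sigma(G)}B_\sigma$. Here $B_\sigma(f)$ depends only on the components $f_S$ with $S\in\sigma$, and is zero if one of them is zero.

Choose a non-zero element $u\in M(\Phi)$, where $\Phi$ is one of the free groups. Write $u=\sum_{j=0}^ru_j$, where $u_j\neq0$ lies in the summand $\sigma_j$ of $X(\Phi,N_j)$ and the pairs $(N_j,\sigma_j)$ are distinct. We arrange that $|\sigma_0|$ is maximal. Make the choices of Construction~\ref{cons-V} once for each of the distinct subgroups $N_j$. We obtain surjections
\[
 \pi_j\colon\Phi\to A_j\rtimes G_j,\qquad G_j=\Phi/N_j,\quad A_j=A_{\sigma_j}.
\]
Note that $[N_j,N_j]\leq\ker\pi_j$.

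We use the notation $I(K)\subseteq k[\Phi^m]$ for arbitrary normal subgroups $K$ of $\Phi$. Define
\[
 y_j\colon k[\Phi^m]=k[\Hom(F_m,\Phi)]\to\omega X(F_m),\qquad[\phi]\mapsto\phi^*u_j.
\]
Write $\pi_j\phi=ax$ with $a\in A_j^m$ and $x\in G_j^m$. If $x$ is not surjective, then $\phi^*u_j=0$. Otherwise $\phi^*u_j=B_{\sigma_j}(\bV\phi)(u_j)$, and the components of $\bV\phi$ indexed by $\sigma_j$ are determined by $(a,x)$ and are additive in $a$. It follows that
\begin{equation}\label{eq-kills}
 y_j\text{ vanishes on }I(\ker\pi_j)\text{ and on }I(N_j)^{d+1}.
\end{equation}
For $j=0$ we drop the subscript from $N_0$, $\sigma_0$, $G_0$, $A_0$ and $\pi_0$, and use the notation of Section~\ref{sec-cubes}. By \eqref{eq-kills}, we can regard $y_0$ as a map $\bP\to\omega X$. Its image is $\omega X'$, where $X'$ is the subsystem generated by $u_0$.

\emph{Step 2: an ideal that kills the other terms.} Say that $j\geq1$ is \emph{attached} to $S\in\sigma$ if either $N_j=N$ and $S\notin\sigma_j$, or $N_j$ acts non-trivially on $S$. Let $K_S$ be the intersection of the groups $\ker\pi_j$ for the $j$ attached to $S$. We claim that $A_S\leq\pi(K_S)$.

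To see this, let $K\leq N$ be the common kernel of the crossed homomorphisms chosen for $N$ with values in the modules other than $S$. Then $K$ is normal in $\Phi$ and $\pi(K)=A_S$. Moreover, $K\leq\ker\pi_j$ for all attached $j$ of the first kind. For each attached $j$ of the second kind in turn, replace $K$ by $[[K,N_j],N_j]\leq K\cap\ker\pi_j$. This does not change $\pi(K)$, because $[S,N_j]=S$. The claim follows.

Now suppose that $j\geq1$ is not attached to any $S$. By the maximality of $|\sigma|$ we have $N_j\neq N$. These subgroups have the same index, so the image of $N_j$ in $G$ is a non-trivial normal subgroup, and it acts trivially on $A$. Choose a minimal normal subgroup $T_j$ of $G$ contained in this image. Then $T_j\leq A\,\pi(N_j)$, so $I(T_j)\subseteq I(\pi(N_j))+I(A)$. With $j$ running over these unattached indices, put
\[
 \mathfrak b=\prod_{S\in\sigma}I(K_S)\prod_jI(N_j)^{d+1},\qquad
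 J_A=\prod_{S\in\sigma}I(A_S),\qquad J=\prod_jI(T_j)^{2d+1}.
\]
By \eqref{eq-kills}, the ideal $\mathfrak b\subseteq k[\Phi^m]$ is killed by $y_1,\dots,y_r$. By \eqref{eq-ideals}, its image in $\bP$ contains that of $\mathfrak J=J_AJ$. Note that $\mathfrak J$ has the form in Construction~\ref{cons-cubes}.

\emph{Step 3: the quotient $\omega X'/y_0(\mathfrak J)$ lies in $\sL_{s-1}$.} For $a=(a_S)\in A^m$ and $x\in G^m$, the vanishing property of $B_\sigma$ gives
\[
 y_0\Bigl(\prod_{S\in\sigma}([a_S]-1)\cdot[x]\Bigr)=y_0[ax].
\]
So $y_0(J_A)=\omega X'$. The ideals $J_A$ and $J$ come from different tensor factors in \eqref{eq-Pbar}, so $\mathfrak J\bP=J_A\bP\cap J\bP$. Thus $\omega X'/y_0(\mathfrak J)$ is a subquotient of $\bP/J\bP$, and Proposition~\ref{prop-product} applies.

If we are working in $\sF$, then $\sum_jy_j$ takes values in $M$. Hence $y_0(\mathfrak J)\subseteq y_0(\mathfrak b)\subseteq M$, and the proof is complete.

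\emph{Step 4: the case of $\sE$.} Here we only know that $\sum_jy_j[\phi]\in M$ when $\phi$ is surjective. Apply Lemma~\ref{lem-generic} to the epimorphism
\[
 \mathfrak J\to y_0(\mathfrak J)/(M\cap y_0(\mathfrak J)).
\]
In view of Step 3, it suffices to show that $y_0(c_H\otimes[1])\in M$ whenever $AH=\hG$, where $1$ is a sufficiently long trivial tuple.

Write $c_H=[\eta]\otimes c$, so that $c\in\mathfrak J$. By Step 2, there is an element $\widetilde c\in\mathfrak b$ with the same image in $\bP$ as $c$. Lift $\eta$ to a tuple $\widetilde\eta$ in $\Phi$. Choose a finite tuple $\nu$ generating the open subgroup $N$, and put
\[
 \varepsilon=[1]-([1]-[\nu])^{\otimes(d+1)},\qquad \xi=[\widetilde\eta]\otimes\widetilde c\otimes\varepsilon\in\mathfrak b.
\]
Every tuple that occurs in $\xi$ contains both $\nu$ and $\widetilde\eta$. Since $\widetilde\eta$ generates $\Phi/N$, every such tuple generates $\Phi$. Therefore $y_0(\xi)=\sum_jy_j(\xi)\in M$. On the other hand, $\varepsilon\equiv[1]$ modulo $I(N)^{d+1}$, so $y_0(\xi)=y_0(c_H\otimes[1])$, as required.
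\end{proof}

\begin{Thm}\label{thm-structure}
The following hold both in $\sF$ and in $\sE$. Here $X$ and $X'$ denote simple polynomial systems of index $s$.
\begin{enumerate}
\item Every proper quotient of $\omega X$ lies in $\sL_{s-1}$, and no non-zero subobject does.
\item Every object of $\sL_s$ is noetherian. It has a finite filtration in which each quotient either lies in $\sL_0$, or is a subobject of some $\omega Y$ with $Y$ simple polynomial of index at most $s$.
\item For $M\in\sL_\infty$, the limit of $(\dim M(F_m))^{1/m}$ exists and is the least $s$ with $M\in\sL_s$.
\item Every map from a non-zero subobject of $\omega X$ to $\omega X'$ is the restriction of $\omega g$ for a unique $g\colon X\to X'$.
\item Every object of $\sL_s/\sL_{s-1}$ has finite length, and $\omega$ is an equivalence from the semisimple polynomial systems of index $s$ to the semisimple objects of this category.
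\end{enumerate}
\end{Thm}
\begin{proof}
The first claim in (a) is a special case of Theorem~\ref{thm-isolation}. By Lemma~\ref{lem-dim}, objects of $\sL_{s-1}$ have dimension $o(s^m)$, whereas $\dim\omega X(F_m)$ is asymptotic to $cm^is^m$ for some $c>0$ and $i\geq0$. So every non-zero subobject of $\omega X$ has the same asymptotic dimension as $\omega X$, which gives the second claim.

Up to terms in $\sL_0$, an object of $\sL_s$ has a finite filtration by subquotients of objects $\omega Y$. By (a), each of these is either a subobject of $\omega Y$ or an object of $\sL_{s-1}$. Moreover, an object is noetherian if all its proper quotients are. So (b) follows by induction on $s$, and (c) follows from (b) and the previous paragraph.

For (d), let $M\subseteq\omega(X\oplus X')$ be the graph of the given map $f$. Theorem~\ref{thm-isolation} gives a non-zero $X''\subseteq X\oplus X'$ with $\omega X''/(M\cap\omega X'')\in\sL_{s-1}$. Since $M\cap\omega X'=0$, part (a) shows that $X''\cap X'=0$. Thus $X''$ is the graph of a map $g\colon X\to X'$. The difference $f-\omega g$ vanishes on a non-zero subobject of $\omega X$. Its image is therefore a subobject of $\omega X'$ lying in $\sL_{s-1}$, and so is zero. The same argument gives uniqueness. Part (e) follows from (a), (b) and (d).
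\end{proof}

\begin{Cor}\label{cor-two-three}
Suppose that a class of objects has the two-out-of-three property. If it contains $\sL_0$ and the objects $\omega X$ with $X$ simple polynomial of index at most $s$, then it contains $\sL_s$.
\end{Cor}
\begin{proof}
This follows from parts (a) and (b) of Theorem~\ref{thm-structure} by induction on $s$.
\end{proof}

\begin{Rem}
Lemma~\ref{lem-torsion}(b) was used only for $\sE$. For $\sF$, Theorem~\ref{thm-structure}(b) and Lemma~\ref{lem-Omega} therefore give a proof of the artinian conjecture that does not use well-quasi-orders.
\end{Rem}

\begin{Thm}\label{thm-global}
Theorem~\ref{thmA} holds.
\end{Thm}
\begin{proof}
If $M\in\sA(\U)$ is finitely generated, then $\widehat M$ is a quotient of a finite sum of objects $\te_G$, and so lies in $\sL_\infty$. By Proposition~\ref{prop-compare} and noetherianity, we can regard $\sG(\U)$ as a full subcategory of $\sL_\infty/\sL_0$ that is closed under subquotients. Let $X$ be a simple polynomial system of index $s$. We claim that the following are equivalent: $X$ is outer; $\omega X$ lies in $\sG(\U)$; some non-zero subobject of $\omega X$ lies in $\sG(\U)$.

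By Step 1 in the proof of Theorem~\ref{thm-isolation}, the object $\omega X$ is a quotient of some $P_{\hG}=\bigoplus_H\te_H$. If $X$ is outer, then each map $\te_H\to\omega X$ identifies conjugate surjections. It therefore factors through the representable global representation at $H$, and so $\omega X\in\sG(\U)$.

Conversely, suppose that inner automorphisms act trivially on a non-zero subobject $M\subseteq\omega X$. They preserve the summands $X(F,N)$, so $M(F)$ is contained in the sum of their fixed subspaces. By Gasch\"utz's lemma, $\Aut(F_m)$ permutes the non-zero summands transitively. So whenever the fixed subspaces in rank $m$ are proper, the codimension of $M(F_m)$ is at least the number of these summands, which grows like $s^m$. This codimension is $o(s^m)$, so inner automorphisms act trivially for $m\gg0$. Since $\iota$ is injective, they act trivially for all $m$. This proves the claim.

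Parts (a), (b) and (c) of Theorem~\ref{thmA} now follow from Theorem~\ref{thm-structure}. For (d), let $\sG_s$ consist of the objects of level at most $s$. The inclusion of the semisimple objects of $\sG_s/\sG_{s-1}$ induces an isomorphism on $K$-theory by d\'evissage, and by Theorem~\ref{thm-structure}(e) it lifts to an exact functor with values in $\sG_s$. So the localization sequence of \cite[\S5]{Qui73} gives
\[
 K_0(\sG_s)=K_0(\sG_{s-1})\oplus K_0(\sG_s/\sG_{s-1}),
\]
and (d) follows by induction. In the linear case all systems are outer, and the same proof applies.
\end{proof}

\section{Growth and local cohomology}\label{sec-growth}

In this section we deduce Theorem~\ref{thmB} from Corollary~\ref{cor-two-three}.

\begin{Thm}\label{thm-hilbert}
For $M\in\sL_\infty$ there are polynomials $f_s$, almost all zero and indexed by the orders of the groups in $\U$, with $\dim M(F_m)=\sum_sf_s(m)s^m$. This holds for $m\gg0$ in $\sE$, and for all $m\geq0$ in $\sF$.
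\end{Thm}
\begin{proof}
The objects admitting such a formula have the two-out-of-three property. They include $\sL_0$, and they include the objects $\omega X$ by Lemma~\ref{lem-dim}.
\end{proof}

For $M\in\sE$, let $\Gamma M$ be the subobject of torsion elements. The right derived functors $R^i\Gamma$ are called \emph{local cohomology}. The next lemma is a form of the shift argument familiar from FI- and VI-modules; compare \cite{Nag19}.

\begin{Lem}\label{lem-saturated}
If $M\in\sE$ is the restriction of an object of $\sF$, then $R^i\Gamma M=0$ for all $i\geq0$.
\end{Lem}
\begin{proof}
Let $h\in\sE$ be represented by $F_a$, and let $h^{>b}$ be its part in ranks greater than $b$. Gasch\"utz's lemma gives
\[
 R^i\Gamma M(F_a)=\colim_b\Ext^i(h/h^{>b},M).
\]
Any object concentrated in rank $a$ has a resolution by sums of copies of $\chi=h/h^{>a}$. It therefore suffices to prove that $\Ext^*(\chi,M)=0$ for every $a$.

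Write $\sh=\sh_1$. For any $M'\in\sE$, evaluation at the projection $F_{a+1}\to F_a$ gives a natural map
\[
 \Hom(h^{>a},M')\to M'(F_{a+1})=\Hom(h,\sh M').
\]
This is a nullhomotopy for the map that $\iota\colon M'\to\sh M'$ induces on the two-term complexes $\Hom(h,-)\to\Hom(h^{>a},-)$. Apply this to an injective resolution of $M$, and map its shift to an injective resolution of $\sh M$. We find that $\iota$ induces the zero map $\Ext^*(\chi,M)\to\Ext^*(\chi,\sh M)$. As $\iota$ is split injective, the source is zero.
\end{proof}

\begin{Thm}\label{thm-local}
If $M\in\sL_\infty\subseteq\sE$, then $\bigoplus_{i\geq0}R^i\Gamma M$ has finite total dimension.
\end{Thm}
\begin{proof}
The objects with this property have the two-out-of-three property, and include the objects $\omega X$ by Lemma~\ref{lem-saturated}. Objects that are right Kan extended from rank $a$ vanish in higher ranks. So any $M\in\sL_0$ has an injective resolution by torsion objects, and its total local cohomology is $M$ itself.
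\end{proof}

\section{The Krull filtration}\label{sec-krull}

In this section we prove Theorems~\ref{thmC} and~\ref{thmD}. For an abelian category of noetherian objects, the \emph{Krull filtration} is defined as follows. Its stage $-1$ is zero, and its stage $n$ consists of the objects that have finite length modulo stage $n-1$.

\subsection{The non-modular case}

\begin{Thm}\label{thm-nonmodular}
Suppose that the orders of the groups in $\U$ are invertible in $k$. Then every object of $\sG(\U)$ has finite length. If $W$ is a simple $k[\Out(G)]$-module, then $e_{G,W}$ has a unique simple subobject in $\sG(\U)$. Every simple object arises in this way from a unique pair $(G,W)$, up to isomorphism.
\end{Thm}
\begin{proof}
Let $M$ be a non-zero subobject of $e_{G,W}=W\otimes_{k[\Aut(G)]}\te_G$ in $\sE$, and consider the proof of Theorem~\ref{thm-isolation}. We have $A=0$, and all the ideals $I(T_j)$ are idempotent. So we may replace $\mathfrak J$ by the smaller ideal $\prod_TI(T)$, where $T$ runs once through all minimal normal subgroups of $G$.

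Step 4 then shows that $M$ contains $y_0(C_G)$ up to torsion. This object is non-zero, by Step 3 and Lemma~\ref{lem-generic}. The map $y_0$ has the form $c\mapsto w\otimes c$ for some non-zero $w\in W$. Since $C_G$ is $\Aut(G)$-stable and $W$ is simple, $y_0(C_G)$ does not depend on $w$. It is therefore the unique simple subobject of $e_{G,W}$ in $\sG(\U)$. The quotient has smaller level, so the remaining claims follow from Theorem~\ref{thmA} by induction on the level.
\end{proof}

\subsection{Defining characteristic}
We now work in the setting of Examples~\ref{ex-systems}(b), so all indices are powers of $q$.

\begin{Lem}\label{lem-chain}
Let $X$ be a simple polynomial system of index $q^n$, with $n\geq1$. In $\sF$ and in $\sE$, every non-zero subobject $M\subseteq\omega X$ has a descending chain of subobjects in which infinitely many quotients have level $q^{n-1}$.
\end{Lem}
\begin{proof}
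Let $X$ correspond to $(G,W,L)$. As $W$ embeds in the regular representation, $\omega X$ embeds in the functor
\[
 E(F)=\bigoplus_{x\colon F\twoheadrightarrow G}L(\bV(x)).
\]
Choose a central subgroup $T\leq G$ of order $q$, and write $\bar x$ for the composite of $x\colon F\to G$ with $G\to G/T$. For a finite functor $L'$, let $E'(F)$ be the sum of the spaces $L'(\bV(\bar x))$ over all $x\colon F\to G$ for which $\bar x$ is surjective. This is an object of $\sF$, where maps that destroy the surjectivity of $\bar x$ act by zero. We claim that $E$ embeds in $E'$ for a suitable $L'$.

If $T$ lies in the Frattini subgroup, then $E=E'$ for $L'=L$. Otherwise $G\cong G/T\times T$, and we can write $x=(\bar x,v)$. This is surjective if and only if $\bar x$ is surjective and the class $\bar v\in\bV(\bar x)$ is non-zero. In that case $\bV(x)=\bV(\bar x)/\langle\bar v\rangle$, and exterior multiplication by $\bar v$ embeds this space in $\Lambda^2\bV(\bar x)$. Put $L'(V)=L(\Lambda^2V)\otimes_{\FF_q}V$. The maps $l\mapsto L(\bar v\wedge-)(l)\otimes\bar v$ give a natural embedding $E\to E'$, proving the claim.

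The group $\Hom(F,T)$ acts naturally on $E'(F)$, by translating $x$. Let $I$ be the augmentation ideal of its group algebra. Then
\[
 (I^iE'/I^{i+1}E')(F)=\bigoplus_{\bar x\colon F\twoheadrightarrow G/T}I^i/I^{i+1}\otimes L'(\bV(\bar x)),
\]
which has the form $\omega X_i$ for a polynomial system $X_i$ of index $q^{n-1}$. By Theorem~\ref{thm-structure}(a), each quotient in the chain $M\cap I^iE'$ is zero or has level $q^{n-1}$. The chain has zero intersection, since $I$ is nilpotent for each $F$. If only finitely many quotients were non-zero, then $M$ would have level at most $q^{n-1}$, which is false.
\end{proof}

\begin{Thm}\label{thm-krull}
In defining characteristic, consider $\sG(\U)$, or the category $\sL_\infty/\sL_0$ formed in $\sF$ or in $\sE$. The $n$-th stage of its Krull filtration consists of the objects of level at most $q^n$. The simple objects of the $n$-th layer are indexed by the triples $(G,W,L)$ with $|G|=q^n$.
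\end{Thm}
\begin{proof}
We use induction on $n$. Objects of level at most $q^n$ have finite length modulo those of smaller level, by Theorem~\ref{thm-structure}(e). An object of level $q^{n'}$ with $n'>n$ has a subquotient to which Lemma~\ref{lem-chain} applies with index $q^{n'}$. It therefore has infinite length modulo the objects of level less than $q^n$. The description of the simple objects follows from Theorem~\ref{thm-structure}(e) and Examples~\ref{ex-systems}(b).
\end{proof}

\subsection{Djament's conjecture}
Finally, we specialize to the linear case with $k=\FF_q$. Duality sends $(F,N)$ to $(F^*,N^\perp)$. It identifies coefficient systems of index $q^n$ with objects of $\mathcal F_{\mathrm{Gr},n}$, and $\omega$ with $\omega_n$. By definition $\mathcal K_{-1}=0$, and $\mathcal K_n$ is the preimage in $\mathcal F$ of the localizing subcategory of $\mathcal F/\mathcal K_{n-1}$ generated by the simple objects.

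\begin{Rec}\label{rec-djament}
We use two results from \cite{Dja07}.
\begin{enumerate}
\item The simple objects of $\mathcal F_{\mathrm{Gr},n}$ are the functors $(V,U)\mapsto W(U)\otimes L(V/U)$. Here $W$ is a simple representation of $\mathrm{GL}_n(\FF_q)$, and $L$ is a simple object of $\mathcal F$, which is necessarily a finite functor \cite{Kuh94}. Thus the objects of finite length are exactly our polynomial systems.
\item Let $X\in\mathcal F_{\mathrm{Gr},i}$ and $Y\in\mathcal F_{\mathrm{Gr},n}$ have finite length. If $i<n$, then $\Ext^*_{\mathcal F}(\omega_iX,\omega_nY)=0$. If $i=n$, then the map $\Ext^*(X,Y)\to\Ext^*_{\mathcal F}(\omega_nX,\omega_nY)$ is an isomorphism. See \cite[\S10]{Dja07}.
\end{enumerate}
\end{Rec}

\begin{Thm}\label{thm-djament}
For every $n\geq0$, the functor $\omega_n$ induces an equivalence from the locally finite objects of $\mathcal F_{\mathrm{Gr},n}$ to $\mathcal K_n/\mathcal K_{n-1}$.
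\end{Thm}
\begin{proof}
The objects $P_G$ generate $\mathcal F$. By Lemma~\ref{lem-Omega} and Theorem~\ref{thm-structure}(b), the category $\mathcal F$ is locally noetherian and its noetherian objects form $\sL_\infty$. By Theorem~\ref{thm-krull}, the noetherian objects of $\mathcal K_n$ form $\sL_{q^n}$.

Let $Y\in\mathcal F_{\mathrm{Gr},n}$ have finite length. Recollection~\ref{rec-djament}(b) and Corollary~\ref{cor-two-three} show that $\Ext^*_{\mathcal F}(T,\omega_nY)=0$ for every noetherian $T\in\mathcal K_{n-1}$. Every object of $\mathcal K_{n-1}$ is a transfinite extension of noetherian ones, so the same holds for all $T\in\mathcal K_{n-1}$. Consequently, $\Ext^*(-,\omega_nY)$ is unchanged by passing to $\mathcal F/\mathcal K_{n-1}$.

Using Recollection~\ref{rec-djament}(b) again, we see that the exact functor induced by $\omega_n$ is fully faithful on objects of finite length, and is bijective on their $\Ext^1$ groups. By Theorem~\ref{thm-structure}(e), its essential image contains every simple object of $\mathcal K_n/\mathcal K_{n-1}$. It is therefore an equivalence between the subcategories of objects of finite length. Both categories are locally finite and the functor preserves colimits, so it is an equivalence.
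\end{proof}

\end{document}
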